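\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\A}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\kb}{\overline{k}}
\newcommand{\Sb}{\overline{S}}
\newcommand{\Sr}{S_{\mathrm{reg}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\td}{\operatorname{tr.deg}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\pl}{\operatorname{pl}}

\title{On the invariants of exponential maps\\ on the affine three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
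Let $k$ be a field, $\phi$ a non-trivial exponential map (that is, a $\mathbb G_a$-action) on the polynomial ring $B$ in three variables over $k$, and $A$ its ring of invariants. A theorem of Miyanishi says that $A$ is a polynomial ring in two variables when $k$ has characteristic zero. The corresponding question in positive characteristic has been open.

We prove that $A$ is a polynomial ring over every field $k$, perfect or not. The result is a case of a theorem on two-dimensional factorially closed subrings of polynomial rings in any number of variables, which also applies to invariants of unipotent and of semisimple groups.

We further show that $B$ is faithfully flat over $A$ and that the plinth ideal of $\phi$ is principal. This extends theorems of Bonnet and of Daigle and Kaliman to all characteristics.
\end{abstract}

\section{Introduction}

In what follows $k$ is a field with algebraic closure $\kb$. For a ring $R$, we write $R^{[n]}$ for a polynomial ring in $n$ variables over $R$ and $R^*$ for its group of units.

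Exponential maps are the main tool for deciding whether a given ring is a polynomial ring. The following basic problem concerns the exponential maps of the polynomial ring itself.

\medskip
\noindent
\textbf{Question 1.} Let $\phi$ be a non-trivial exponential map on $B=k^{[3]}$. Is the ring of invariants $B^{\phi}$ equal to $k^{[2]}$?

\medskip
M. Miyanishi \cite{Mi} gave the answer in characteristic zero. His result, combined with a theorem of T. Kambayashi \cite{Ka} for fields which are not algebraically closed, reads as follows.

\medskip
\noindent
\textbf{Theorem A.} {\it If $k$ has characteristic zero, then $B^\phi=k^{[2]}$ for every non-trivial exponential map $\phi$ on $B=k^{[3]}$.}

\medskip
Much of the theory of $\mathbb G_a$-actions on $\A^3$ rests on Theorem A. For example, P. Bonnet \cite{Bo} went on to show that the quotient map $\A^3\to\A^2$ is surjective, D. Daigle and S. Kaliman \cite{DK} that the plinth ideal is principal, and Kaliman \cite{Kal} that free actions are translations.

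In positive characteristic only partial answers were available. P. Russell's characterisation of the plane \cite{Ru} applies when $k$ is perfect and $B^\phi$ is known to be regular. The case $B=(B^\phi)^{[1]}$ is the cancellation theorem for the plane, proved over arbitrary fields by S.M. Bhatwadekar and N. Gupta \cite{BG}. H. Kojima \cite{Koj} treated the case in which $B^\phi$ has a non-trivial exponential map of its own. S. Kuroda \cite{Ku2} constructed actions of rank three and found their invariants to be polynomial rings. P.M.S. Sai Krishna \cite{SK} records Question 1 as open and gives another sufficient condition. We settle the question.

\medskip
\noindent
\textbf{Theorem B.} {\it Let $k$ be any field and $\phi$ a non-trivial exponential map on $B=k^{[3]}$. Then $B^\phi=k^{[2]}$.}

\medskip
Our main result (Theorem \ref{main}) is more general. Let $A\subseteq k^{[n]}$ be a subalgebra of transcendence degree two which contains two polynomials with independent differentials. If $A\otimes_k\kb$ is factorially closed in $\kb^{[n]}$, then $A=k^{[2]}$. In particular, the invariants of a connected unipotent or semisimple group acting on $\A^n$ form a polynomial ring whenever they have transcendence degree two (Corollary \ref{groups}). For linear actions of semisimple groups in characteristic zero, this is a theorem of G. Kempf \cite{Ke}.

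Our proof has parallels with the method used by P. Ghosh and N. Gupta \cite{GG} for linear hyperplanes. They pass to associated graded rings to reduce an equation to a short normal form. They then feed the triviality of the $K$-theory of a polynomial ring into a localisation sequence, which eliminates the non-trivial normal forms. Here the localisation sequence, for units and divisor classes, shows that the boundary and the singularities of $\Spec A$ have unimodular intersection matrices. If $A\neq k^{[2]}$, the first fact determines an associated graded ring of $A$, and the second removes all lower terms from the equation of $A$. What remains is the surface $X^2+Y^3+Z^5=0$, which we exclude. That this surface is the only obstacle in characteristic zero is the insight of \cite{Mi}, based on \cite{MT}. We reach it through the minimal model theory of surfaces, without topological arguments.

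Imperfect fields present a second difficulty, because the plane has non-trivial purely inseparable forms (see \cite{Sa} for recent work on forms with a $\mathbb G_a$-action). We show that such a form never embeds separably in a polynomial ring (Theorem \ref{forms}). The proof uses a characteristic $p$ version of the inequality of Shestakov and Umirbaev \cite{SU}.

In section 4 we apply the comparison of $G$-theory sequences from \cite{GG} to the inclusion $B^\phi\subseteq B$. It shows that $B$ is faithfully flat over $B^\phi$ (Theorem \ref{flat}), and hence that the plinth ideal is principal (Corollary \ref{plinth}).

Section 2 collects the definitions and the known results that we need.

\section{Preliminaries}

The field of fractions of a domain $R$ is written $Q(R)$.

\medskip
\noindent
{\bf Definition.} A subring $A$ of a domain $B$ is {\it factorially closed} if $0\neq bb'\in A$, with $b,b'\in B$, implies $b,b'\in A$.

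\medskip
Such a subring is algebraically closed in $B$, and $A=Q(A)\cap B$. If $B$ is a UFD, then so is $A$, and prime elements of $A$ stay prime in $B$.

\medskip
\noindent
{\bf Definition.} An {\it exponential map} on a $k$-algebra $B$ is the coaction $\phi:B\to B[U]$ of an action of $\mathbb G_a$ on $\Spec B$. Its ring of invariants is $B^\phi=\{b\in B\mid \phi(b)=b\}$, and $\phi$ is {\it non-trivial} if $B^\phi\ne B$. In that case let $d$ be the least positive value of $\deg_U\phi(s)$ for $s\in B$. The {\it plinth ideal} $\pl(\phi)$ consists of the coefficients of $U^d$ in those $\phi(s)$ which have degree at most $d$.

\medskip
The following facts are standard (see \cite[Section 2]{CM}).

\begin{lem}\label{exp}
Let $\phi$ be a non-trivial exponential map on a $k$-domain $B$ and $A=B^\phi$. Then $A$ is factorially closed in $B$, $\pl(\phi)$ is a non-zero ideal of $A$, and $B[u^{-1}]=A[u^{-1}]^{[1]}$ for $0\neq u\in\pl(\phi)$. The formation of $A$ commutes with extension of $k$.
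\end{lem}

Let $B=k[T_1,\dots,T_n]$. We extend the total degree $\deg$ to $Q(B)$, and to rational tensors by
$$
\deg\Big(\sum g_I\, dT_{i_1}\otimes\cdots\otimes dT_{i_m}\Big)=m+\max_I\deg g_I .
$$
Differential forms are viewed as alternating tensors. The degree is additive on products, and $\deg dg\leqslant\deg g$. For $m\geqslant1$, a non-zero tensor with coefficients in $B$ has positive degree.

\medskip
\noindent
{\bf Definition.} A $k$-subalgebra $A\subseteq B$ of transcendence degree two is {\it separably embedded} if $df\wedge dg\neq0$ in $\Omega^2_{B/k}$ for some $f,g\in A$.

\medskip
This condition holds over $k$ if and only if it holds over an extension of $k$. For $k=\kb$ it says that $Q(B)\otimes\Omega_{Q(A)/k}\to\Omega_{Q(B)/k}$ is injective, that is, $Q(B)$ is separable over $Q(A)$.

If $k$ is perfect of characteristic $p>0$, the Cartier operator $\cC$ sends closed $2$-forms of $B$ to $2$-forms of $B$ (\cite[Theorem 7.2]{Kz}). It is additive, vanishes on exact forms and satisfies
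\begin{equation}\label{cartier}
\cC\big(h^p(fg)^{p-1}df\wedge dg\big)=h\,df\wedge dg,\qquad \deg\cC(\theta)\leqslant\tfrac1p\deg\theta .
\end{equation}
The inequality holds because the inverse Cartier isomorphism multiplies the degree of a homogeneous form by $p$.

Next we quote four results on subalgebras and forms of polynomial rings.

\begin{thm}\label{known}
\begin{enumerate}
\item[\rm(i)] {\rm(\cite{Za})} If $L$ is a subfield of $Q(k^{[n]})$ containing $k$ and $\td_kL\leqslant2$, then $L\cap k^{[n]}$ is finitely generated over $k$.
\item[\rm(ii)] {\rm(\cite{AEH})} A normal $k$-subalgebra of $k^{[n]}$ of transcendence degree one is $k^{[1]}$.
\item[\rm(iii)] {\rm(\cite[Theorem 2.3.1]{RS})} Let $R\subseteq A$ be domains with $A$ finitely generated over $R$, and let $u$ be a product of primes of $R$ with $A[u^{-1}]=R[u^{-1}]^{[1]}$. Suppose that each prime factor $v$ of $u$ is prime in $A$, that $vA\cap R=vR$, and that $R/vR$ is algebraically closed in $A/vA$. Then $A=R^{[1]}$.
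\item[\rm(iv)] {\rm(\cite{Ka})} If $A\otimes_kL=L^{[2]}$ for a finite separable extension $L$ of $k$, then $A=k^{[2]}$.
\end{enumerate}
\end{thm}

The next three statements concern surfaces over an algebraically closed field of any characteristic. The first is due to Lipman \cite[Theorem 12.1 and Sections 16, 17]{Li}.

\begin{thm}\label{lipman}
Consider a resolution of the spectrum of the local ring of a rational surface singularity.
\begin{enumerate}
\item[\rm(i)] A line bundle of non-negative degree on every exceptional curve is generated by its sections.
\item[\rm(ii)] The divisor class group of the completed local ring is the cokernel of the intersection matrix of the exceptional curves.
\end{enumerate}
\end{thm}

The second combines the minimal model and abundance theorems for log surfaces (\cite[Theorems 1.1 and 1.2]{Ta}, and \cite{Fu} in characteristic zero).

\begin{thm}\label{mmp}
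Let $\Sb$ be a normal projective surface with at most rational double points, and $D$ a reduced simple normal crossing divisor in its smooth locus. Suppose $H^0(\Sb,m(K_{\Sb}+D))=0$ for all $m\geqslant1$. Then there is a birational morphism $\mu:\Sb\to W$ onto a normal $\mathbb Q$-factorial projective surface such that, with $D_W=\mu_*D$, the pair $(W,D_W)$ is divisorially log terminal (dlt) and one of the following holds.
\begin{enumerate}
\item[\rm(a)] There is a morphism from $W$ onto a curve for which $-(K_W+D_W)$ is relatively ample.
\item[\rm(b)] $W$ has Picard number one and $-(K_W+D_W)$ is ample.
\end{enumerate}
\end{thm}

The third contains all that we use about dlt pairs (\cite[Theorem 2.31 and Section 3.3]{Ko}).

\begin{thm}\label{dlt}
Let $(W,D_W)$ be as above. The components of $D_W$ are smooth. At a point where two of them meet, $W$ is smooth and $D_W$ has a normal crossing. Let $P_1,\dots,P_s$ be the singular points of $W$ on a component $C$. Each $P_i$ is a rational singularity, whose minimal resolution is a chain of smooth rational curves. The strict transform of $C$ meets this chain once, transversally, on an end curve. If $m_i\geqslant2$ is the absolute value of the determinant of the chain, then
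$$
(K_W+C)\cdot C=\deg K_C+\sum_{i=1}^s\Big(1-\frac1{m_i}\Big).
$$
\end{thm}

Finally, for a Noetherian ring $R$, let $G_i(R)$ be the $i$-th $K$-group of the category of finitely generated $R$-modules. The following is in \cite[Sections 5--7]{Qu}.

\begin{thm}\label{gtheory}
\begin{enumerate}
\item[\rm(i)] The maps $G_i(R)\to G_i(R^{[n]})$ are isomorphisms.
\item[\rm(ii)] For $u\in R$ there is an exact sequence, compatible with flat ring homomorphisms,
$$
G_2(R)\to G_2(R[u^{-1}])\to G_1(R/uR)\to G_1(R)\to G_1(R[u^{-1}]).
$$
\item[\rm(iii)] Let $\Spec R$ be a reduced affine curve whose components have function fields $L_1,\dots,L_r$. Then the image of $G_1(R)\to\prod L_i^*$ lies in the kernel of the divisor map from $\prod L_i^*$ to the group of zero-cycles on $\Spec R$.
\end{enumerate}
\end{thm}

\section{On Theorem B}

We treat algebraically closed fields first. Up to the end of Theorem \ref{closed} we assume the following.

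\medskip
\noindent
{\it The field $k$ is algebraically closed, $B=k^{[n]}$, and $A$ is a factorially closed, separably embedded $k$-subalgebra of $B$ of transcendence degree two.}

\medskip
Then $A$ is a UFD with $A^*=k^*$, and it is finitely generated by Theorem \ref{known}(i). Put $S=\Spec A$, let $\Sr$ be its smooth locus, and let $\pi:\A^n\to S$ be the induced morphism. If a prime $b$ of $B$ divides a non-zero element of $A$, then $b\in A$ and $bB\cap A=bA$. So $\pi$ maps no divisor to a point, and
\begin{equation}\label{codim}
\operatorname{codim}\pi^{-1}(P)\geqslant2\quad\text{for every closed point }P\in S.
\end{equation}

By a {\it completion} of $S$ we mean a normal projective surface $\Sb\supseteq S$ which is smooth along $D=\Sb\setminus S$ and for which $D$ is a simple normal crossing divisor. Completions exist by resolution of surface singularities. Since $S$ is affine, $D$ is connected.

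\begin{lem}\label{vanish}
For every completion and every $m\geqslant1$, $H^0(\Sb,m(K_{\Sb}+D))=0$.
\end{lem}

\begin{proof}
View a section $\theta$ as a section of $\Omega^1(\log D)^{\otimes2m}$ on the smooth locus of $\Sb$. By \eqref{codim}, $\pi^*\theta$ is regular in codimension one, so it has coefficients in $B$.

The valuation $-\deg$, restricted to $Q(A)$, has a centre $\xi$ on $\Sb$. Non-constant elements of $A$ have positive degree, so $\xi\in D$. The elements of $\cO_{\Sb,\xi}$ have degree at most zero. The module $\Omega^1(\log D)_\xi$ is generated by forms $du/u$ with $u\in Q(A)^*$, and these also have degree at most zero. Hence $\deg\pi^*\theta\leqslant0$, which forces $\pi^*\theta=0$. As $A$ is separably embedded, $\theta=0$.
\end{proof}

We now use the localisation sequence.

\begin{prop}\label{unimod}
The surface $S$ is rational and has at most rational double points. Moreover:
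\begin{enumerate}
\item[\rm(i)] For every completion, the components of $D$ form a basis of $\Pic\Sb$, and their intersection matrix has determinant $\pm1$.
\item[\rm(ii)] The completion of $A$ at each maximal ideal is a UFD.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\sigma:V\to\Sb$ be the minimal resolution. By Lemma \ref{vanish} all plurigenera of $V$ vanish, so $V$ is birationally ruled (\cite[Chapter 13]{Ba}). The base curve is dominated by $\A^n$, so $V$ is rational.

As $H^1(V,\cO_V)=0$, the Leray spectral sequence embeds $H^0(R^1\sigma_*\cO_V)$ in $H^2(\Sb,\cO_{\Sb})$. The latter is dual to $H^0(\Sb,K_{\Sb})$, which vanishes by Lemma \ref{vanish}. Thus the singularities are rational. They are Gorenstein, because $A$ is a two-dimensional affine UFD. Hence they are rational double points.

Let $\Lambda$ be the free abelian group on the components of $D$ and the exceptional curves of $\sigma$. In the exact sequence
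$$
\cO(\Sr)^*/k^*\longrightarrow\Lambda\longrightarrow\Pic V\longrightarrow\Pic\Sr
$$
the outer terms are $A^*/k^*$ and the class group of $A$, and both are zero. So $\Lambda=\Pic V$. The same sequence on the locally factorial surface $\Sb$ gives the basis in (i).

Since $V$ is rational, the intersection form on $\Pic V$ is unimodular. Now $\Lambda$ is the orthogonal sum of the lattice of $D$ and the lattices of the individual singular points. So each summand is unimodular. This proves (i), and (ii) follows from Theorem \ref{lipman}(ii).
\end{proof}

\begin{lem}\label{cylinder}
Let $W$ be a normal projective surface and $D'$ a reduced divisor such that $W\setminus D'$ is isomorphic to an open subset of $S$. Suppose that $K_W+D'$ has negative degree on the generic fibre of a morphism from $W$ onto a curve. Then $A=k^{[2]}$.
\end{lem}

\begin{proof}
After Stein factorisation, the generic fibre $\Phi$ is a regular projective curve over the function field $L$ of the base, with $H^0(\cO_\Phi)=L$. The divisor $D'$ meets $\Phi$, because $S$ contains no complete curve. The inequality
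$$
2h^1(\cO_\Phi)-2+\deg D'|_\Phi<0
$$
therefore gives $h^1(\cO_\Phi)=0$ and $\deg D'|_\Phi=1$. Hence $\Phi\setminus D'\cong\A^1_L$, and $S$ has an open subset $\Spec R^{[1]}$ with $\dim R=1$.

The complement of this affine open set is a divisor, which is principal. So $A[u^{-1}]=R^{[1]}$ for some $u\in A$, and $u\in R$ because $u$ is a unit of $R^{[1]}$. The ring $R_0=R\cap A$ is factorially closed in $A$, and $R=R_0[u^{-1}]$. By Theorem \ref{known}(ii), $R_0=k[f]$ for some $f$. The primes $f-c$ of $R_0$ stay prime in $A$, and $R_0/(f-c)=k$ is algebraically closed. Theorem \ref{known}(iii) gives $A=R_0^{[1]}$.
\end{proof}

The next result finds the equation of $A$ from an associated graded ring. We give $X,Y,Z$ the weights $15,10,6$.

\begin{prop}\label{shape}
Suppose $A\neq k^{[2]}$. Then $S$ is singular, and $A\cong k[X,Y,Z]/(F)$ with
\begin{equation}\label{F}
F=X^2+Y^3+Z^5+(\text{terms of weight less than }30).
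\end{equation}
\end{prop}

\begin{proof}
Choose a completion $\Sb$. By Lemma \ref{vanish} and Proposition \ref{unimod}, we have $\mu:\Sb\to W$ as in Theorem \ref{mmp}.

\smallskip
\noindent
{\it Step 1: the boundary.} The set $\mu(D)$ is connected. It is not finite, since otherwise every element of $A$ would be regular on $W$. Hence $\mu(D)=D_W$. Every curve contracted by $\mu$ meets $D$, so $W\setminus D_W$ is isomorphic to an open subset of $S$. Lemma \ref{cylinder} now excludes case (a) of Theorem \ref{mmp}, and we are in case (b).

Suppose $D_W$ is reducible. Any two curves on $W$ meet. By Theorem \ref{dlt} and the inequality $(K_W+D_W)\cdot C<0$, each component $C$ meets the rest of $D_W$ in at most one point. So $D_W=C_1+C_2$, and the two curves cross at a single smooth point. As $W$ is rational of Picard number one, there is a rational function $h$ with $\dv h=a_1C_1-a_2C_2$ and $a_1,a_2>0$. Its indeterminacy is resolved by a morphism $\tau:W'\to W$ which successively blows up crossing points of the boundary. If $D'$ is the reduced total transform of $D_W$, then $K_{W'}+D'=\tau^*(K_W+D_W)$. Thus Lemma \ref{cylinder} applies to $h:W'\to\bP^1$, a contradiction.

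So $D_W=C$ is irreducible. If $D$ has $r$ components, then $\Sb$ has Picard number $r$ by Proposition \ref{unimod}(i), and $\mu$ contracts exactly $r-1$ curves. These must all be components of $D$. Therefore $S=W\setminus C$.

\smallskip
\noindent
{\it Step 2: numerical data.} With the notation of Theorem \ref{dlt}, we have $C\cong\bP^1$ and
\begin{equation}\label{platonic}
\sum_{i=1}^s(1-1/m_i)<2 .
\end{equation}
Let $\tau:W'\to W$ now be the minimal resolution of $P_1,\dots,P_s$, and $C'\cong C$ the strict transform of $C$. Then $W'$ is a completion of $S$.

Let $E_1,\dots,E_l$ be the chain over $P_i$, with $E_1$ meeting $C'$. Let $E_h^*$ be the $\mathbb Q$-divisor supported on the chain with $E_h^*\cdot E_{h'}=-\delta_{hh'}$. Near the chain, $\tau^*C=C'+E_1^*$. By Cramer's rule, the coefficient of $E_1$ is $1/m_i$ in $E_l^*$ and $q_i/m_i$ in $E_1^*$. Here $q_i$ is the absolute determinant of $E_2,\dots,E_l$. We have $0<q_i<m_i$, and $q_i=1$ only if $l=1$.

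Thus $C^2=C'^2+\sum q_i/m_i$, and $C^2>0$. Replacing $C'$ by $\tau^*C$, we see that the intersection matrix of $W'\setminus S$ has determinant $\pm m_1\cdots m_s\,C^2$. By Proposition \ref{unimod}(i),
\begin{equation}\label{degree}
C'^2+\sum_{i=1}^s\frac{q_i}{m_i}=C^2=\frac1N,\qquad\text{where }N=m_1\cdots m_s .
\end{equation}
It follows that the $m_i$ are pairwise coprime. By \eqref{platonic}, either $s\leqslant2$, or $s=3$ and we may take $(m_1,m_2,m_3)=(2,3,5)$.

\smallskip
\noindent
{\it Step 3: the graded ring.} Filter $A$ by $A_j=H^0(W,\cO_W(jC))$, $j\geqslant0$. Choose $t\in Q(A)$ with a simple zero along $C$, and put $\Delta=(\tau^*C-\dv t)|_{C'}$. This is a $\mathbb Q$-divisor on $C$ of degree $1/N$, with fractional part $\sum(q_i/m_i)P_i$. We claim that $g\mapsto(gt^j)|_C$ gives an exact sequence
\begin{equation}\label{ses}
0\to\cO_W((j-1)C)\to\cO_W(jC)\to\cO_C(\lfloor j\Delta\rfloor)\to0 .
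\end{equation}
A local section $g$ of $\cO_W(jC)$ satisfies $\dv g+j\tau^*C\geqslant0$ on $W'$. So the map is defined, and it has the stated kernel. Only its surjectivity at $P_i$ needs proof.

Let $e$ be the remainder of $jq_i$ modulo $m_i$, and consider $M=j\tau^*C-eE_l^*$ near the chain over $P_i$. We have $M\cdot E_h=0$ for $h<l$ and $M\cdot E_l=e\geqslant0$. The coefficients of $C'$ and $E_1$ in $M$ are integers, and the equations $M\cdot E_h=0$ show in turn that the other coefficients are integers. By Theorem \ref{lipman}(i), there is $g\in Q(A)$ such that $\dv g+M$ is effective near the chain and avoids the point $C'\cap E_1$. Then $g$ is a section of $\cO_W(jC)$ near $P_i$, and $\dv((gt^j)|_C)+j\Delta$ has coefficient $e/m_i<1$ at $P_i$. So $(gt^j)|_C$ generates $\cO_C(\lfloor j\Delta\rfloor)$ at $P_i$, and the claim holds.

By \eqref{platonic}, $\deg\lfloor j\Delta\rfloor>-2$ for $j\geqslant0$, so $H^1(C,\lfloor j\Delta\rfloor)=0$. Also $H^1(W,\cO_W)=0$, as $W$ is normal and rational. From \eqref{ses} and induction, $H^1(W,\cO_W(jC))=0$ for all $j\geqslant0$. Hence
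$$
\gr A=\bigoplus_{j\geqslant0}H^0(C,\lfloor j\Delta\rfloor).
$$

\noindent
{\it Step 4: the equation.} If $s<2$, add points $P_i$ with $m_i=1$ so that $s=2$. To a non-zero element $g$ of degree $j$ in $\gr A$ attach the effective $\mathbb Q$-divisor $\dv g+j\Delta$. It has degree $j/N$, so it determines $j$, and it determines $g$ up to a scalar. It is a sum of divisors of the form $P_i/m_i$ and of points of $C$.

The divisor $(N/m_i)\Delta-P_i/m_i$ has degree zero and is integral away from $P_i$. So it is integral, and therefore principal. Thus $P_i/m_i$ is attached to an element $\xi_i$ of degree $N/m_i$. The piece of degree $N$ has dimension two, and any two of the $\xi_i^{m_i}$ form a basis of it. Each point of $C$ is attached to an element of this piece. It follows that the $\xi_i$ generate $\gr A$. Consequently their lifts generate $A$, and $A_j$ is spanned by the monomials of weight at most $j$ in these lifts.

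If $s=2$, then $A=k^{[2]}$, contrary to our assumption. So $s=3$. The $\xi_i$ have degrees $15,10,6$, and after scaling, $\xi_1^2+\xi_2^3+\xi_3^5=0$. The lifts therefore satisfy a relation $F$ of the form \eqref{F}. It is irreducible because its top form is. As $\dim A=2$, we get $A\cong k[X,Y,Z]/(F)$.

\smallskip
\noindent
{\it Step 5: $S$ is singular.} By \eqref{degree}, $15q_1+10q_2+6q_3\equiv1\pmod{30}$. So every $q_i$ is $1$, and $C'^2=-1$. The three chains are therefore single curves $L_1,L_2,L_3$, of self-intersection $-2,-3,-5$. Suppose $S$ is smooth. Then $W'$ is a smooth rational surface whose Picard group has basis $C',L_1,L_2,L_3$, so $K_{W'}^2=10-4=6$. But adjunction on these four curves gives $K_{W'}=-2C'-L_1-L_2-L_3$, whose square is $-2$. This is a contradiction.
\end{proof}

We next remove the lower terms.

\begin{lem}\label{cone}
If $A\neq k^{[2]}$, then $A\cong k[X,Y,Z]/(X^2+Y^3+Z^5)$.
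\end{lem}

\begin{proof}
Translations preserve the form \eqref{F}, so we may assume that the origin is a singular point of $F=0$. By Proposition \ref{unimod}(ii), $k[[X,Y,Z]]/(F)$ is a UFD. A non-zero linear form does not lie in the square of its maximal ideal, so it is irreducible, and hence prime. Thus $F$ restricts to an irreducible power series on every plane through the origin. By Hensel's lemma, for any positive weights, the lowest form of such a restriction is not a product of two coprime non-constant forms. We use this four times.

The quadratic part of $F$ defines a conic. If the conic were reduced, a general line would meet it in two distinct points, which is excluded. So the quadratic part is $(X+c_1Y+c_2Z)^2$. Take $X+c_1Y+c_2Z$ as the new $X$. Listing the remaining monomials of weight less than $30$, we get
$$
F=X^2+\alpha XZ^2+(Y^3+\beta_1Y^2Z+\beta_2YZ^2+\beta_3Z^3)+\gamma YZ^3+\delta Z^4+Z^5 .
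$$
Restriction to $X=0$ shows that the cubic in brackets is $(Y+c_3Z)^3$. Taking $Y+c_3Z$ as the new $Y$, we obtain
$$
F=(X^2+\alpha XZ^2+\delta'Z^4)+Y^3+\gamma YZ^3+Z^5 .
$$
Restriction to $Y=0$, with weights $2,1$ for $X,Z$, shows that the new bracket is $(X+c_4Z^2)^2$. After another change of $X$ we have $F=X^2+Y^3+\gamma YZ^3+Z^5$. Finally, on $X=0$ with weights $3,2$ for $Y,Z$, the lowest form is $Y(Y^2+\gamma Z^3)$. Hence $\gamma=0$.
\end{proof}

\begin{thm}\label{closed}
Under the standing assumptions, $A=k^{[2]}$.
\end{thm}

\begin{proof}
Otherwise, by Lemma \ref{cone}, $A=k[x,y,z]$ with the single relation $x^2+y^3+z^5=0$. Here $x,y,z$ are pairwise non-associate primes of $A$, and hence of $B$. Let $p$ be the characteristic of $k$.

\smallskip
\noindent
{\it Case} 1: $p\in\{2,3,5\}$. Differentiation kills exactly one term of the relation. It leaves
$$
i\,u^{i-1}du+j\,v^{j-1}dv=0,
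$$
where $u,v$ are two of $x,y,z$, and $i,j\geqslant2$ are prime to $p$. So $v$ divides every partial derivative of $u$, and $u$ divides every partial derivative of $v$. A prime is not a $p$-th power, so $du\neq0$ and $dv\neq0$. We get $\deg v<\deg u<\deg v$, which is absurd.

\smallskip
\noindent
{\it Case} 2: $p=0$ or $p>5$. Then $A\cong k[U_1,U_2]^\Gamma$, where $\Gamma\subset\mathrm{SL}_2(k)$ is the binary icosahedral group, of order $120$ (Klein; see \cite{Ar} for $p>5$). The map $\A^2\setminus\{0\}\to\Sr$ is an \'etale $\Gamma$-torsor. By \eqref{codim} and purity of the branch locus, its pull-back to $\pi^{-1}(\Sr)$ extends to a $\Gamma$-torsor on $\A^n$. This torsor is trivial, since $\A^n$ has no non-trivial connected \'etale Galois cover of degree invertible in $k$ (\cite[Expos\'es X and XIII]{SGA}).

A section of the torsor gives an $A$-algebra homomorphism $k[U_1,U_2]\to B$. It is injective, because $k[U_1,U_2]$ is a domain integral over $A$. So $B$ contains a proper integral extension of $A$. But $A$ is algebraically closed in $B$, a contradiction.
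\end{proof}

We now drop the standing assumptions and turn to arbitrary fields. Let $x,y\in k^{[n]}$ satisfy $dx\wedge dy\neq0$. On the polynomial ring $k[x,y]$, let $w$ be the weighted degree with $w(x)=\deg x$ and $w(y)=\deg y$. We call $w(G)$ the {\it weight} of $G$, and write $G^w$ for the component of highest weight. Clearly $\deg G\leqslant w(G)$.

If the leading forms $\overline x,\overline y\in k^{[n]}$ are algebraically independent, equality always holds. Suppose they are dependent, and write $\deg y/\deg x=a/b$ in lowest terms. Then $\overline y^{\,b}/\overline x^{\,a}$ is algebraic over $k$, so it is a constant $c\in k^*$. The relations between $\overline x$ and $\overline y$ are generated by the absolutely irreducible polynomial
$$
H=y^b-cx^a .
$$
For $G\neq0$, let $m(G)$ be the multiplicity of $H$ in $G^w$. Then $\deg G=w(G)$ if and only if $m(G)=0$.

In characteristic zero the following estimate is the Shestakov--Umirbaev inequality \cite{SU}, in the form given by Kuroda \cite{Ku1}. Its proof there uses repeated differentiation. We use the Cartier operator instead, in the way familiar from the theory of $F$-pure thresholds.

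\begin{lem}\label{su}
Suppose that $k$ has characteristic $p>0$ and that $\overline x,\overline y$ are algebraically dependent. Put $\varepsilon=\deg x+\deg y-\deg(dx\wedge dy)$. Then for $0\neq G\in k[x,y]$,
$$
\deg G\geqslant w(G)-m(G)\,\varepsilon .
$$
\end{lem}

\begin{proof}
We may assume $k=\kb$ and $m=m(G)\geqslant1$. Put $\omega=dx\wedge dy$, $q=p^\nu$ and $r=\lfloor(q-1)/m\rfloor$. Write
$$
G^r=\sum_{0\leqslant i,j<q}G_{ij}^{\,q}\,x^iy^j,\qquad G_{ij}\in k[x,y].
$$
Different summands have no monomial in common. So $(G^w)^r$ is the sum of the terms $(G_{ij}^w)^qx^iy^j$ for which
\begin{equation}\label{top}
q\,w(G_{ij})+w(x^iy^j)=r\,w(G).
\end{equation}
As $H^q$ does not divide $(G^w)^r$, there is a pair $(i,j)$ satisfying \eqref{top} with $m(G_{ij})=0$. For this pair $\deg G_{ij}=w(G_{ij})$.

All forms in $k[x,y]\,\omega$ are closed, and $x^sy^t\omega$ is exact unless $s\equiv t\equiv-1\pmod p$. By \eqref{cartier},
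$$
\cC^{\nu}\big(G^rx^{q-1-i}y^{q-1-j}\omega\big)=G_{ij}\,\omega ,
$$
and therefore
$$
q\big(w(G_{ij})+\deg\omega\big)\leqslant r\deg G+(q-1)(\deg x+\deg y)-w(x^iy^j)+\deg\omega .
$$
Together with \eqref{top} this gives $r\,(w(G)-\deg G)\leqslant(q-1)\varepsilon$. Divide by $r$ and let $\nu\to\infty$.
\end{proof}

\begin{thm}\label{forms}
Let $k$ be any field and $A$ a separably embedded subalgebra of $B=k^{[n]}$ with $A\otimes_k\kb=\kb^{[2]}$. Then $A=k^{[2]}$.
\end{thm}

\begin{proof}
The ring $A$ becomes a polynomial ring over a finite extension of $k$. This extension is a separable extension followed by a tower of purely inseparable extensions of degree $p$. By Theorem \ref{known}(iv) and induction, we may assume that
$$
A':=A\otimes_kk'=k'^{[2]},\qquad k'=k(\alpha),\quad\alpha^p\in k,\quad\alpha\notin k .
$$
Let $\partial$ be the $B$-derivation of $B\otimes_kk'$ with $\partial\alpha=1$. It preserves $A'$ and does not raise degrees. A $\partial$-stable $k'$-subspace $M$ of $A'$ is spanned by $M\cap A$. Indeed, if $\sum_{i\leqslant l}a_i\alpha^i\in M$ with $a_i\in A$ and $l<p$, then applying $\partial^l$ gives $a_l\in M$, and we continue by induction.

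Choose $x,y$ with $A'=k'[x,y]$, $\deg x\leqslant\deg y$ and $\deg x+\deg y$ minimal. Then $dx\wedge dy\neq0$, and we use the notation introduced before Lemma \ref{su}, over $k'$. For $G\in A'$ we have
\begin{equation}\label{chain}
G_x\,\partial x+G_y\,\partial y=\partial G-\partial_0G,
\end{equation}
where $\partial_0$ differentiates the coefficients of $G$ as a polynomial in $x,y$. Note that $w(\partial_0G)\leqslant w(G)$.

It is enough to show that $\partial$ does not raise weights. For then the subspaces $\{w\leqslant w(x)\}$ and $\{w\leqslant w(y)\}$ are spanned by elements of $A$. So $A$ contains a pair $x_0,y_0$ obtained from $x,y$ by an affine or a triangular substitution, and $A=k[x_0,y_0]$.

If $\overline x,\overline y$ are algebraically independent, then $w=\deg$ and we are done. Assume that they are dependent. If $b=1$, replacing $y$ by $H$ contradicts minimality. So $2\leqslant b<a$. Rescale $\deg$ and $w$ by a common positive factor so that $\deg x=b$ and $\deg y=a$. Elements of weight less than $ab$ satisfy $\deg=w$.

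Call $G\in A'$ {\it exceptional} if $\deg G\leqslant a<w(G)$. If neither $\partial x$ nor $\partial y$ is exceptional, then $w(\partial x)\leqslant b$ and $w(\partial y)\leqslant a$, and by \eqref{chain}, $\partial$ does not raise weights. We may therefore assume that exceptional elements exist. We shall be free to replace $x$ by $\lambda x+\lambda'$ with $\lambda\neq0$, or $y$ by $y+\lambda x$, since these substitutions do not change the function $w$.

\smallskip
\noindent
{\it Step 1: the exceptional elements.} Let $G$ be exceptional and $G^w=H^mG_0$, where $m=m(G)\geqslant1$. Since $\varepsilon<a+b$, Lemma \ref{su} gives
$$
a\geqslant\deg G>m(ab-a-b)+w(G_0).
$$
If $b\geqslant3$, then $ab-2a-b=(a-1)(b-2)-2>0$, which is impossible. So $b=2$, $a$ is odd, $G_0$ is a constant, and one of the following holds:
\begin{equation}\label{types}
\begin{aligned}
&m=1,\quad w(G)=2a,\quad\deg G>a-2;\\
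&m=2,\quad a=3,\quad w(G)=12,\quad\deg G>2 .
\end{aligned}
\end{equation}
From now on $G$ is an exceptional element of least weight.

\smallskip
\noindent
{\it Step 2: neither $G_x$ nor $G_y$ lies in $k'$.} Suppose one of them does. The forms $dG$, $dx$, $dy$ have degree at most $a$, and $dx$, $dy$ have positive degree. From $dG=G_x\,dx+G_y\,dy$ we see that the other partial derivative has degree less than $a$. It is not exceptional, by the choice of $G$, so its weight is less than $a$.

Thus both $G_x$ and $G_y$ have weight less than $a\leqslant w(G)-a$. It follows that both partial derivatives of $H^m$ vanish, so $p$ divides $m$. Hence $p=m=2$ and $a=3$. Now $G_x,G_y\in k'+k'x$. The identities $G_{xx}=0$ and $G_{yx}=G_{xy}$ show that both are constants. So
$$
G=G_1^2+G_x\,x+G_y\,y
$$
with $G_1\in\kb[x,y]$, $w(G_1)=6$ and $\deg G_1\leqslant3/2$. Expand $G_1$ in a basis of $\kb$ over $k'$. One of its components is an exceptional element of weight $6<w(G)$, a contradiction.

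\smallskip
\noindent
{\it Step 3: conclusion.} As $\deg\partial G\leqslant a$, the element $\partial G$ is exceptional or has weight at most $a$.

\smallskip
\noindent
{\it Case} 1: $(a,w(G))\neq(3,6)$. By \eqref{types}, every exceptional element has weight $w(G)$ and degree greater than $2$. So $\partial x$ is not exceptional, and $k'+k'x$ is $\partial$-stable. We may then assume $x\in A$, that is, $\partial x=0$. Now \eqref{chain} gives $w(G_y\,\partial y)\leqslant w(G)$. By Step 2, $w(\partial y)<w(G)$, so $\partial y$ is not exceptional either.

\smallskip
\noindent
{\it Case} 2: $a=3$ and $w(G)=6$. Up to a scalar, $G$ is the sum of $y^2-cx^3$ and a linear combination of $xy,x^2,y,x,1$. If $p\neq2$, we remove the term $xy$ by completing the square. By Step 2, the pair $(w(G_x),w(G_y))$ is then $(4,3)$ or $(2,3)$ if $p\neq2$, and it is $(4,2)$ if $p=2$.

By \eqref{types}, $\partial x$ has weight $6$ if it is exceptional, and weight at most $2$ otherwise. Likewise $\partial y$ has weight $6$ or $12$ if it is exceptional, and weight at most $3$ otherwise. Suppose at least one of them is exceptional. Then the two terms on the left of \eqref{chain} have different weights, and the larger is one of $8,9,10,14,15$. But the right side has weight $12$ or weight at most $6$. Hence neither $\partial x$ nor $\partial y$ is exceptional.
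\end{proof}

We can now state the main theorem.

\begin{thm}\label{main}
Let $k$ be any field and $A$ a separably embedded subalgebra of $k^{[n]}$ of transcendence degree two, such that $A\otimes_k\kb$ is factorially closed in $\kb^{[n]}$. Then $A=k^{[2]}$.

In particular, $B^\phi=k^{[2]}$ for every non-trivial exponential map $\phi$ on $B=k^{[3]}$.
\end{thm}

\begin{proof}
The first assertion follows from Theorems \ref{closed} and \ref{forms}. For the second, put $A=B^\phi$. By Lemma \ref{exp}, $A\otimes_k\kb$ is factorially closed in $\kb^{[3]}$, and $Q(B)=Q(A)(s)$ with $s$ transcendental over $Q(A)$. So $\td_kA=2$. The three-dimensional space $\Omega_{Q(B)/k}$ is spanned by $ds$ and the differentials of elements of $A$. Hence $A$ is separably embedded.
\end{proof}

\begin{ex}
(i) In Theorem \ref{main} it is not enough that $A\otimes_k\kb$ be a UFD. The ring $k[U_1,U_2]^\Gamma$ in the proof of Theorem \ref{closed} is a separably embedded UFD, and it is singular.

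(ii) In Theorem \ref{forms} the embedding cannot be omitted. Let $c\in k\setminus k^p$ and $R=k[X,Y]/(Y^p-X-cX^p)$, the standard non-trivial form of the line. Then $R^{[1]}$ is a form of the plane, and $R^{[1]}\neq k^{[2]}$ by Theorem \ref{known}(ii).
\end{ex}

The theorem applies to many groups other than $\mathbb G_a$. The action below need not be linear.

\begin{cor}\label{groups}
Let $\mathcal G$ be a smooth connected linear algebraic group over $k$ with no non-trivial character over $\kb$. Suppose that $\mathcal G$ acts on $B=k^{[n]}$ and that $\td_kB^{\mathcal G}=2$. Then $B^{\mathcal G}=k^{[2]}$.
\end{cor}

\begin{proof}
Invariants commute with field extension, so we may check the hypotheses of Theorem \ref{main} with $k=\kb$. Take a non-zero invariant rational function. As $\mathcal G$ is connected, it preserves each component of its divisor. So it multiplies each prime factor of the numerator and of the denominator by a character, and therefore fixes it. Thus $B^{\mathcal G}$ is factorially closed, and $Q(B^{\mathcal G})$ is the fixed field of $\mathcal G(k)$ in $Q(B)$. A field is separable over the fixed field of any group of automorphisms (\cite[AG 2.4]{Bor}). Hence $B^{\mathcal G}$ is separably embedded.
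\end{proof}

\section{Quotient maps and Plinth ideals}

In this section $k$ is any field, $\phi$ is a non-trivial exponential map on $B=k^{[3]}$, and $A=B^\phi$. By Theorem \ref{main}, $A\subseteq B$ is an inclusion of polynomial rings. It becomes a polynomial extension when one element is inverted. This is the situation in which Ghosh and Gupta \cite{GG} compare localisation sequences. A related comparison of homology groups over $\mathbb C$ appears in \cite{Kal}.

\begin{thm}\label{flat}
The ring $B$ is faithfully flat over $A$. In particular, the quotient map $\A^3\to\A^2$ is surjective.
\end{thm}

\begin{proof}
We may assume $k=\kb$. By \eqref{codim}, all non-empty closed fibres of $\A^3\to\A^2$ have dimension one. Both varieties are smooth, so $B$ is flat over $A$ (\cite[Theorem 23.1]{Ma}).

Suppose that the fibre over some closed point is empty. Then we can write $A=k[f,g]$ with $(f,g)B=B$. By Lemma \ref{exp}, there is a product $u=u_1\cdots u_r$ of pairwise non-associate primes of $A$, with $u_1=f$, such that $B[u^{-1}]=A[u^{-1}]^{[1]}$. Write $A_u$ and $B_u$ for these localisations. Theorem \ref{gtheory}(ii) gives a commutative diagram with exact rows:
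$$
\minCDarrowwidth14pt
\begin{CD}
G_2(A)@>>>G_2(A_u)@>>>G_1(A/uA)@>>>G_1(A)@>>>G_1(A_u)\\
@VVV @VVV @VVV @VVV @VVV\\
G_2(B)@>>>G_2(B_u)@>>>G_1(B/uB)@>>>G_1(B)@>>>G_1(B_u).
\end{CD}
$$
The four outer vertical maps are isomorphisms by Theorem \ref{gtheory}(i). By the Five Lemma, so is the middle one.

Multiplication by $g$ is an automorphism of the module $B/fB$, and so defines a class in $G_1(B/uB)$. Let $\eta\in G_1(A/uA)$ be its preimage. Each $u_i$ is prime in $B$, and $u_iB\cap A=u_iA$. Localising at the generic points, we get a commutative square
$$
\begin{CD}
G_1(A/uA)@>>>\prod_iQ(A/u_iA)^*\\
@VVV @VVV\\
G_1(B/uB)@>>>\prod_iQ(B/u_iB)^*
\end{CD}
$$
whose right vertical map is injective. Hence $\eta$ has image $(g,1,\dots,1)$ in $\prod_iQ(A/u_iA)^*$. The divisor of this element is the point $f=g=0$, with multiplicity one. This contradicts Theorem \ref{gtheory}(iii).
\end{proof}

As in characteristic zero \cite{DK}, faithful flatness controls the plinth ideal.

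\begin{cor}\label{plinth}
The ideal $\pl(\phi)$ of $A$ is principal.
\end{cor}

\begin{proof}
Since $A$ is a Noetherian UFD, it suffices to show that $h=\gcd(a,a')$ lies in $\pl(\phi)$ for all non-zero $a,a'\in\pl(\phi)$. Choose $s,s'\in B$ such that $\phi(s),\phi(s')$ have the least positive degree $d$ and leading coefficients $a,a'$. Then $\phi(a's-as')$ has degree less than $d$. So $a's-as'$ lies in $A\cap(a,a')B$, which is $(a,a')A$ by Theorem \ref{flat}.

After subtracting elements of $A$ from $s$ and $s'$, we may assume $a's=as'$. The elements $a/h$ and $a'/h$ are coprime in $A$, and hence in $B$. Thus $s=(a/h)s_0$ for some $s_0\in B$. Then $\phi(s_0)$ has degree $d$ and leading coefficient $h$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AEH} S.S. Abhyankar, P. Eakin and W. Heinzer, {\it On the uniqueness of the coefficient ring in a polynomial ring}, J. Algebra 23 (1972), 310--342.

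\bibitem{Ar} M. Artin, {\it Coverings of the rational double points in characteristic $p$}, in: Complex Analysis and Algebraic Geometry, Iwanami Shoten, 1977, 11--22.

\bibitem{Ba} L. B\u adescu, {\it Algebraic Surfaces}, Springer, 2001.

\bibitem{BG} S.M. Bhatwadekar and N. Gupta, {\it A note on the cancellation property of $k[X,Y]$}, J. Algebra Appl. 14 (2015).

\bibitem{Bo} P. Bonnet, {\it Surjectivity of quotient maps for algebraic $(\mathbb C,+)$-actions and polynomial maps with contractible fibres}, Transform. Groups 7 (2002), 3--14.

\bibitem{Bor} A. Borel, {\it Linear Algebraic Groups}, second edition, Springer, 1991.

\bibitem{CM} A.J. Crachiola and L. Makar-Limanov, {\it An algebraic proof of a cancellation theorem for surfaces}, J. Algebra 320 (2008), 3113--3119.

\bibitem{DK} D. Daigle and S. Kaliman, {\it A note on locally nilpotent derivations and variables of $k[X,Y,Z]$}, Canad. Math. Bull. 52 (2009), 535--543.

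\bibitem{Fu} O. Fujino, {\it Minimal model theory for log surfaces}, Publ. Res. Inst. Math. Sci. 48 (2012), 339--371.

\bibitem{GG} P. Ghosh and N. Gupta, {\it On the triviality of a family of linear hyperplanes}, Adv. Math. 428 (2023); arXiv:2206.15210.

\bibitem{SGA} A. Grothendieck, {\it Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{Kal} S. Kaliman, {\it Free $\mathbb C_+$-actions on $\mathbb C^3$ are translations}, Invent. Math. 156 (2004), 163--173.

\bibitem{Ka} T. Kambayashi, {\it On the absence of nontrivial separable forms of the affine plane}, J. Algebra 35 (1975), 449--456.

\bibitem{Kz} N. Katz, {\it Nilpotent connections and the monodromy theorem}, Publ. Math. IH\'ES 39 (1970), 175--232.

\bibitem{Ke} G. Kempf, {\it Some quotient surfaces are smooth}, Michigan Math. J. 27 (1980), 295--299.

\bibitem{Koj} H. Kojima, {\it Notes on the kernels of locally finite higher derivations in polynomial rings}, Comm. Algebra 44 (2016), 1924--1930.

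\bibitem{Ko} J. Koll\'ar, {\it Singularities of the Minimal Model Program}, Cambridge University Press, 2013.

\bibitem{Ku1} S. Kuroda, {\it A generalization of the Shestakov--Umirbaev inequality}, J. Math. Soc. Japan 60 (2008), 495--510.

\bibitem{Ku2} S. Kuroda, {\it Polynomial automorphisms of characteristic order and their invariant rings}, arXiv:2202.00262.

\bibitem{Li} J. Lipman, {\it Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES 36 (1969), 195--279.

\bibitem{Ma} H. Matsumura, {\it Commutative Ring Theory}, Cambridge University Press, 1986.

\bibitem{Mi} M. Miyanishi, {\it Normal affine subalgebras of a polynomial ring}, in: Algebraic and Topological Theories (Kinosaki, 1984), Kinokuniya, 1986, 37--51.

\bibitem{MT} M. Miyanishi and S. Tsunoda, {\it Non-complete algebraic surfaces with logarithmic Kodaira dimension $-\infty$ and with non-connected boundaries at infinity}, Japan. J. Math. 10 (1984), 195--242.

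\bibitem{Qu} D. Quillen, {\it Higher algebraic $K$-theory I}, in: Lecture Notes in Math. 341, Springer, 1973, 85--147.

\bibitem{Ru} P. Russell, {\it On affine-ruled rational surfaces}, Math. Ann. 255 (1981), 287--302.

\bibitem{RS} P. Russell and A. Sathaye, {\it On finding and cancelling variables in $k[X,Y,Z]$}, J. Algebra 57 (1979), 151--166.

\bibitem{Sa} D. Saha, {\it On triviality of $\mathbb A^2$-forms admitting a nontrivial $\mathbb G_a$-action}, arXiv:2603.26289.

\bibitem{SK} P.M.S. Sai Krishna, {\it A note on $\mathbb G_a$-actions in positive characteristic}, arXiv:2312.12555.

\bibitem{SU} I.P. Shestakov and U.U. Umirbaev, {\it Poisson brackets and two-generated subalgebras of rings of polynomials}, J. Amer. Math. Soc. 17 (2004), 181--196.

\bibitem{Ta} H. Tanaka, {\it Minimal models and abundance for positive characteristic log surfaces}, Nagoya Math. J. 216 (2014), 1--70.

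\bibitem{Za} O. Zariski, {\it Interpr\'etations alg\'ebrico-g\'eom\'etriques du quatorzi\`eme probl\`eme de Hilbert}, Bull. Sci. Math. 78 (1954), 155--168.

\end{thebibliography}

\end{document}
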